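# Prasad's conjecture for Galois periods of supercuspidal L-packets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Prasad's multiplicity formula for Galois pairs for all regular supercuspidal L-packets of tamely ramified p-adic groups, for every quadratic extension. We also prove its stable form, and the equivalence of distinction with base change, for every supercuspidal parameter when p is odd and prime to the order of the Weyl group. The main step is a sign identity for the two devices of Kaletha's *Epipelagic L-packets and rectifying characters*: the toral invariant, and χ-data normalised by Langlands constants.

## 1. Introduction

### 1.1. The conjecture

Let $F$ be a finite extension of $\mathbb Q_p$ with $p$ odd. Let $E/F$ be a quadratic extension, with nontrivial automorphism $\sigma$ and character $\eta:\Gamma_F\to\{\pm1\}$. Let $H$ be a quasi-split connected reductive $F$-group that splits over a tame extension, and let $\Omega$ be its Weyl group.

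Prasad [Pra] attaches two objects to $H$ and $E/F$.

* The L-group ${}^LH^{\rm op}=\hat H\rtimes W_F$, in which the usual action of each $w\notin W_E$ is composed with the pinned Chevalley involution.
* A quadratic character $\omega$ of $H'(F)$, for every inner form $H'$ of $H$. Its parameter is $w\mapsto(2\rho)(\eta(w))\in Z(\hat H)$, where $2\rho$ is the sum of the positive coroots of $\hat H$.

For a representation $\pi$ of $H'(E)$, put $m_{H'}(\pi)=\dim\operatorname{Hom}_{H'(F)}(\pi,\omega)$.

Let $\varphi:W_E\to\hat H\rtimes W_E$ be a *supercuspidal* parameter, that is, a discrete parameter trivial on $\mathrm{SL}_2$. Let $S_\varphi$ be its centraliser in $\hat H$. We assume throughout that one of Kaletha's constructions applies:

* $p\nmid|\Omega|$ and $\varphi$ is arbitrary [K3]; or
* $\varphi$ is regular, $p$ is not bad for $H$, and $p\nmid|\pi_0(Z_H)|\,|\pi_1(H_{\rm der})|$ [K2].

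We then have packets $\Pi_\varphi(H')$ of representations of $H'(E)$. Each member $\pi$ has an enhancement $\rho_\pi$. For pure inner forms this is an irreducible representation of $\pi_0(S_\varphi)$. We normalise it by a Whittaker datum whose character is trivial on the $F$-points of the unipotent radical; §2.4 gives the precise normalisation.

Let $\mathcal E$ be the set of L-homomorphisms $\tilde\varphi:W_F\to{}^LH^{\rm op}$ whose restriction to $W_E$ equals $\varphi$. The group $S_\varphi$ acts on $\mathcal E$ by conjugation. The group $Z=Z(\hat H)^{\Gamma_F}$, formed with the action belonging to $H$, acts by multiplying $\tilde\varphi(w)$ for $w\notin W_E$. These actions commute. Following Kottwitz, we identify $\beta\in H^1(F,H)$ with a character of $Z/Z^\circ$, and we write $H_\beta$ for the corresponding pure inner form.

**Prasad's conjecture** ([Pra]; see also [BP2], [Wa]) asserts that, for $\pi\in\Pi_\varphi(H)$,

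$$\sum_{\beta\in H^1(\mathrm{Gal}(E/F),H(E))}m_{H_\beta}(\pi)=\sum_{\tilde\varphi\in\mathcal E/S_\varphi}\dim\rho_\pi^{S_{\tilde\varphi}}.\tag{1}$$

### 1.2. Previous results

There are results for particular groups, including $\mathrm{GL}_n$ (Kable [Kab]), unitary groups (Feigon–Lapid–Offen [FLO]), $\mathrm{SL}_n$ (Anandavardhanan–Prasad [AP]), some groups of small rank (Lu [Lu]), and classical groups (Beuzart-Plessis–Wan [BPW]).

For general groups, Beuzart-Plessis [BP1] treated Steinberg representations and proved that stable multiplicities agree on inner forms. Zhang [Z1, Z2] proved the necessary conditions in depth zero, under some assumptions, and gave a criterion for distinction in terms of inducing data.

The best general result on (1) for supercuspidal packets that I know is due to Wang [Wa]. He proves (1) for regular $\varphi$ when **$E/F$ is unramified**. For ramified $E/F$ he treats $\mathrm{SL}_2$, $\mathrm{GL}_2$, and $\mathrm{GL}_n$ and $\mathrm U_n$ with $n$ odd. He reduces the general regular case to a conjectural identity between quadratic characters.

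### 1.3. New results

Write $[V:\nu]$ for the multiplicity of $\nu$ in $V$. We shall see that $\mathcal E/Z^\circ$ is finite.

**Theorem A.** *Let $\varphi$ be regular. Then (1) holds for every $H$ and every $E/F$. More precisely, for each $\beta\in H^1(F,H)$ and $\pi\in\Pi_\varphi(H_\beta)$,*

$$m_{H_\beta}(\pi)=\big[\mathbb C[\mathcal E/Z^\circ]:\rho_\pi\boxtimes\beta\big].$$

*If this number is nonzero, then $\pi\circ\sigma\cong\pi^\vee$.*

In particular, the member with $\rho_\pi=1$ satisfies $m_H(\pi)=|\mathcal E/(S_\varphi\times Z)|$.

In general, $S_\varphi$ has a canonical abelian normal subgroup $\hat S^{\Gamma_E}$ (§2.2). It equals $S_\varphi$ when $\varphi$ is regular.

**Theorem B.** *Let $\varphi$ be as in §1.1, not necessarily regular.*

*(i) For every inner form $H'$ of $H$,*

$$\sum_{\pi\in\Pi_\varphi(H')}\dim(\rho_\pi)\,m_{H'}(\pi)=|\mathcal E/Z|.$$

*Hence $\Pi_\varphi(H')$ has an $\omega$-distinguished member if and only if $\varphi$ is a base change from $H^{\rm op}$.*

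*(ii) For every $\beta\in H^1(F,H)$ and every character $\nu$ of $\pi_0(\hat S^{\Gamma_E})$,*

$$\sum_{\pi\in\Pi_\varphi(H_\beta)}[\rho_\pi:\nu]\,m_{H_\beta}(\pi)=\big[\mathbb C[\mathcal E/Z^\circ]:\nu\boxtimes\beta\big].$$

Theorem A settles the ramified case and separates the contributions of the forms $H_\beta$. Theorem B goes beyond regular parameters, for unramified as well as ramified $E/F$.

For non-regular $\varphi$ we do not prove (1) member by member. There the bijection $\pi\mapsto\rho_\pi$ depends on choices [K3], and Theorem B uses only the restriction of $\rho_\pi$ to $\hat S^{\Gamma_E}$, which does not.

### 1.4. Method

The key idea of [K1] is to factor a parameter through a torus using χ-data determined by Langlands constants, and then to correct the resulting character by the toral invariant. We show that for tori defined over $F$, this normalisation turns the signs in the period into Prasad's character (§4). The Langlands constants are evaluated by the Fröhlich–Queyrut theorem.

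The strategy of indexing both sides of (1) by $F$-tori, and a root-by-root formula for $\omega$, appear in [Wa]. We do not rely on the reduction made there. We prove a period formula for the possibly reducible representations in non-regular packets (§5), and then count (§6).

## 2. Kaletha's packets

All Moy–Prasad filtrations are normalised by the valuation $\operatorname{ord}$ of $F$. For a cyclic group $C$ of even order, $\operatorname{sgn}_C$ is its character of order two.

### 2.1. Tori and χ-data

Fix Galois-stable pinnings of $H$ and $\hat H$, with tori $T_0$ and $\hat T_0$. Put $X=X^*(T_0)=X_*(\hat T_0)$, and let $R\subset X$ be the set of roots. Write $\gamma_H$ for the action of $\gamma\in\Gamma_F$ on $X$.

Let $K$ be $F$ or $E$. A *$K$-torus of type $H$* is a torus $T$ with character lattice $X$ on which each $\gamma\in\Gamma_K$ acts by an element $\gamma_T\in\Omega\gamma_H$. A $K$-embedding $T\to H'$ is *admissible* if it is conjugate over $\bar F$ to the identification $T=T_0$ followed by the inner twist.

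Let $K_\alpha\supset K_{\pm\alpha}$ be the fields of definition of $\alpha$ and $\{\pm\alpha\}$. The root $\alpha$ is *asymmetric*, *unramified symmetric* or *ramified symmetric* according as this extension is trivial, unramified quadratic or ramified quadratic.

* *a-data* are elements $a_\alpha\in K_\alpha^\times$ with $a_{\gamma\alpha}=\gamma a_\alpha$ and $a_{-\alpha}=-a_\alpha$.
* *χ-data* are characters $\chi_\alpha$ of $K_\alpha^\times$ with $\chi_{\gamma\alpha}\circ\gamma=\chi_\alpha$ and $\chi_{-\alpha}=\chi_\alpha^{-1}$. For symmetric $\alpha$, the character $\chi_\alpha$ must extend the quadratic character attached to $K_\alpha/K_{\pm\alpha}$.

All our χ-data are tamely ramified. They define L-embeddings ${}^Lj_\chi$ of ${}^LT$ that are the identity on $\hat T_0$ [LS, §2.6]. We use the following theorem ([Sch]; see also [K4]), which holds for any quasi-split group.

**Base change.** If $\chi$ is a set of χ-data over $F$, then $\chi_{E,\alpha}=\chi_\alpha\circ N_{E_\alpha/F_\alpha}$ defines χ-data over $E$. The restriction of ${}^Lj_\chi$ over $W_E$ is $\hat T_0$-conjugate to ${}^Lj_{\chi_E}$.

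### 2.2. The torus and character of $\varphi$

We recall [K2, §5.2] and [K3, §4.1]. Let $\hat M$ and $\hat C$ be the connected centralisers in $\hat H$ of $\varphi(P_E)$ and $\varphi(I_E)$. Then $\hat C$ is a torus, and its centraliser in $\hat M$ is a maximal torus of $\hat H$. We conjugate $\varphi$ so that this torus is $\hat T_0$.

The action of $\varphi$ on $\hat T_0$ defines a tame elliptic $E$-torus $S$ of type $H$, and $\hat S^{\Gamma_E}\subset S_\varphi$. Factoring $\varphi$ through ${}^Lj_\chi$ gives a character $\theta_\chi$ of $S(E)$.

Its dependence on $\chi$ is as follows ([LS, Cor. 2.5.B and §3.5], in the formulation of [K4]). Given $t\in S(E)$, choose a $\Gamma_E$-equivariant family $\delta_\alpha\in E_\alpha^\times$ with $\delta_\alpha/\delta_{-\alpha}=\alpha(t)$. Then

$$\theta_\chi(t)\,\Delta(\chi)\ \text{ is independent of }\chi,\qquad\text{where }\ \Delta(\chi)=\prod_{\alpha\in R/\Gamma_E}\chi_\alpha(\delta_\alpha).\tag{2}$$

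Some conventions replace $\Delta$ by its inverse. This is immaterial, since all values of $\Delta$ that we use are $\pm1$.

The restriction $\theta_+$ of $\theta_\chi$ to $S(E)_{0+}$ does not depend on $\chi$. Let $r_\alpha$ be the depth of $\theta_+\circ N_{E_\alpha/E}\circ\alpha^\vee$, with $r_\alpha=0$ if this character is trivial. Then $R^0=\{\alpha:r_\alpha=0\}$ is the set of coroots of $\hat M$. No root in $R^0$ is ramified symmetric over $E$.

Fix a character $\psi$ of $F$ that is trivial on $\mathfrak p_F$ but not on $O_F$. Fix $\iota\in E^\times$ with $\sigma\iota=-\iota$, and put $\Lambda(y)=\psi(\operatorname{tr}_{E/F}(\iota y))$. Thus

$$\Lambda|_F=1,\qquad\Lambda\circ\sigma=\Lambda^{-1}.$$

We call a-data for $S$ *normalised* if $\iota a_\alpha$ is a unit for $\alpha\in R^0$ and, for $\alpha\notin R^0$,

$$\theta_+\big(N_{E_\alpha/E}\,\alpha^\vee(1+y)\big)=\Lambda\big(\operatorname{tr}_{E_\alpha/E}(a_\alpha y)\big)\qquad(y\in E_\alpha,\ \operatorname{ord}y\ge r_\alpha).\tag{3}$$

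Equation (3) determines $a_\alpha$ up to principal units, and it gives $\operatorname{ord}(\iota a_\alpha)=-r_\alpha$.

The χ-data $\chi'$ of [K2, (4.7.2)], which generalise those of [K1], are defined as follows. For asymmetric $\alpha$, $\chi'_\alpha=1$. For unramified symmetric $\alpha$, it is the unramified quadratic character. For ramified symmetric $\alpha$, it is the tame choice satisfying

$$\chi'_\alpha(2a_\alpha)=\lambda_{E_\alpha/E_{\pm\alpha}}(\Lambda\circ\operatorname{tr}_{E_{\pm\alpha}/E}),\tag{4}$$

where $\lambda$ is the Langlands constant.

### 2.3. The representations

Let $j:S\to H'_E$ be admissible, and let $x$ be the point of the reduced building attached to $jS$. Put $\mathfrak h=\operatorname{Lie}H'$. Let $J_E(\alpha)$ be the set of jumps of the filtration at $x$ on $\mathfrak h_\alpha(E_\alpha)$. For $t\in S(E)$ the element $\alpha(t)$ is a unit, and we write $\bar\alpha$ for its reduction. Following [FKS, Def. 3.1], define

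$$\epsilon_\sharp(t)=\prod_{\alpha\text{ asym.}}\operatorname{sgn}_{k_{E_\alpha}^\times}(\bar\alpha)\prod_{\alpha\text{ unram. sym.}}\operatorname{sgn}_{k_{E_\alpha}^1}(\bar\alpha),\qquad
\epsilon_f(t)=\prod_{\substack{\alpha\text{ ram. sym.}\\ \bar\alpha=-1}}f(\alpha).$$

All products are over orbits of $\Gamma_E\times\{\pm1\}$. Those in $\epsilon_\sharp$ are restricted to $\alpha\notin R^0$ with $r_\alpha/2\in J_E(\alpha)$. The group $k^1_{E_\alpha}$ is the kernel of the norm to $k_{E_{\pm\alpha}}$.

The sign $f(\alpha)$ is the toral invariant of [K1]. It is the value of the quadratic character of $E_\alpha/E_{\pm\alpha}$ at $[X_\alpha,\tau X_\alpha]/H_\alpha$, where $0\ne X_\alpha\in\mathfrak h_\alpha(E_\alpha)$, $H_\alpha=d\alpha^\vee(1)$, and $\tau\in\Gamma_E$ sends $\alpha$ to $-\alpha$.

Let $\pi_j$ be the representation given by Yu's original construction for the torus $jS$ and the character

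$$\vartheta_j=\theta_{\chi'}\,\epsilon_\sharp\,\epsilon_f.$$

This is the definition in [K2, §5.3]. It agrees with the definition in [K3], which uses the twisted Yu construction and other χ-data $\chi''$. Indeed, the twist is by $\epsilon_\sharp\epsilon_\flat\epsilon_f$, and $\epsilon_\flat$ is the difference between $\chi'$ and $\chi''$ [FKS, §§3, 4.2, 4.4].

The representation $\pi_j$ is a finite direct sum of supercuspidal representations, and it is irreducible for regular $\varphi$. The packet $\Pi_\varphi(H')$ consists of the constituents of all the $\pi_j$. With $j$ running over $H'(E)$-conjugacy classes, we have [K3, §4]

$$\bigoplus_j\pi_j=\bigoplus_{\pi\in\Pi_\varphi(H')}\pi^{\oplus\dim\rho_\pi}.\tag{5}$$

### 2.4. The parametrisation

Let $T$ be a $K$-torus of type $H$, with a-data $a$. Write $\gamma_T=w_\gamma\gamma_H$, and let $n(w)$ be the Tits lift of $w$ given by the pinning. By [LS, §2.3],

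$$n_a(\gamma)=\prod_{\alpha>0,\ \gamma_T^{-1}\alpha<0}\alpha^\vee(a_\alpha)\cdot n(w_\gamma)$$

is a cocycle of $\Gamma_K$ in $H_{\rm sc}$. Since $H^1(K,H_{\rm sc})=1$, we can write $n_a(\gamma)=g^{-1}\gamma(g)$. Then $j_a=\operatorname{Ad}(g):T\to H_K$ is admissible and well defined up to $H(K)$-conjugacy.

Let $j_0$ be the embedding $j_a$ of $S$ for normalised a-data. It does not depend on their choice. Indeed, for symmetric $\alpha$ the ratio of two choices is a norm from $E_\alpha$. So all the ratios have the form $d_\alpha d_{-\alpha}$ for an equivariant family $d$. The cocycle then changes to $y\,n_a(\gamma)\gamma(y)^{-1}$, with $y=\prod_{\alpha>0}\alpha^\vee(d_\alpha)$, and the embedding is unchanged.

The pinning and $\Lambda$ define a Whittaker datum $\mathfrak w$ as in §1.1. Kaletha's base point is the embedding $j_{\mathfrak w}$ whose representation has a $\mathfrak w$-generic constituent. For large $p$ it is determined by the Kostant section ([K2, Lemma 6.2.2], [FKS, §4.4]). By [Ko2, Thm. 5.1], that condition says that the splitting invariant for normalised a-data is trivial, which means $j_{\mathfrak w}=j_0$. We use $j_0$ as the base point for every $p$.

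For a pure inner form, an admissible $j$ has an invariant $\operatorname{inv}(j_0,j)\in H^1(E,S)$. We view it as a character of $\pi_0(\hat S^{\Gamma_E})$. The parametrisation of [K2, §5.3] and [K3, §4] satisfies

$$[\pi_j:\pi]=[\rho_\pi:\operatorname{inv}(j_0,j)].\tag{6}$$

## 3. Extensions of the parameter

Let $\mathcal T$ be the finite set of $F$-tori $T$ of type $H$ with $T_E=S$. They are tame and elliptic. For $T\in\mathcal T$, let $T^{\rm op}$ be the torus with action $\eta(\gamma)\gamma_T$ on $X$. The Chevalley involution acts on $X$ as $-1$ modulo $\Omega$. Hence the $T^{\rm op}$ are exactly the $F$-forms of $S$ of type $H^{\rm op}$.

Every $\tilde\varphi\in\mathcal E$ normalises $\hat M$ and $\hat C$, and therefore $\hat T_0$. So

$$\mathcal E=\bigsqcup_{T\in\mathcal T}\mathcal E_T,$$

where $\mathcal E_T$ consists of the extensions that act on $\hat T_0$ as on $\hat T^{\rm op}$.

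Fix $T\in\mathcal T$ and χ-data $\chi^{\rm op}$ for $T^{\rm op}$.

**Lemma 3.1.** *The set $\mathcal E_T$ is nonempty if and only if $\theta_{\chi^{\rm op}_E}$ is trivial on $T(F)$. In that case it is a torsor under $\hat T^{\Gamma_F}$. The group $Z$ acts through its inclusion in $\hat T^{\Gamma_F}$, and $\hat S^{\Gamma_E}$ acts through the norm $s\mapsto s\,\sigma_T(s)$.*

*Proof.* Every element of $\mathcal E_T$ factors through ${}^Lj_{\chi^{\rm op}}$. By base change, $\mathcal E_T\neq\emptyset$ if and only if the parameter of $\theta_{\chi_E^{\rm op}}$ lies in the image of the restriction map

$$H^1(W_F,\hat T^{\rm op})\to H^1(W_E,\hat S).$$

This map is dual to the norm $T^{\rm op}(E)\to T^{\rm op}(F)$. On $T(E)=T^{\rm op}(E)$ the norm is $t\mapsto t\,\sigma_T(t)^{-1}$. It has kernel $T(F)$ and open image, which proves the first claim.

Two elements of $\mathcal E_T$ differ on $W_F\smallsetminus W_E$ by left multiplication by some $z\in\hat T_0$. Such a modification is a homomorphism exactly when $z$ is fixed by $\Gamma_E$ and $z\,\sigma_{T^{\rm op}}(z)=1$. This means $z\in\hat T^{\Gamma_F}$. Conjugation by $s$ is the modification by $s\,\sigma_{T^{\rm op}}(s)^{-1}=s\,\sigma_T(s)$. ∎

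**Notation for orbits.** From now on $\Gamma_F$ acts on $R$ through $T$. Let $O$ be an orbit of $\Gamma_F\times\{\pm1\}$, and choose $\alpha\in O$. Put $L=F_{\pm\alpha}$. Define characters of $\Gamma_L$, equivalently of $L^\times$, by

$$\gamma\alpha=\kappa(\gamma)\alpha,\qquad\eta_L=\eta|_{\Gamma_L}.$$

Then $\kappa$ cuts out $F_\alpha$, and $\kappa\eta_L$ cuts out the corresponding field $F_\alpha^{\rm op}$ for $T^{\rm op}$. Also $E_\alpha=EF_\alpha$ and $E_{\pm\alpha}=EL$.

If $\eta_L\ne1$, then $O$ is a single orbit of $\Gamma_E\times\{\pm1\}$. If $\eta_L=1$, it consists of two such orbits, interchanged by any $\gamma\notin\Gamma_E$.

For $t\in T(F)$ we choose the family $\delta$ in (2) to be $\Gamma_F$-equivariant, so that $\delta_\alpha\in F_\alpha^\times$. This is possible by Hilbert's Theorem 90 if $\kappa\neq1$, and by taking $(\delta_\alpha,\delta_{-\alpha})=(\alpha(t),1)$ otherwise.

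**Lemma 3.2.** *For $t\in T(F)$ we have $\Delta(\chi_E^{\rm op})=\prod_O\eta_L(\delta_\alpha\delta_{-\alpha})=\omega(t)$.*

*Proof.* We compute the contribution of $O$ to $\Delta(\chi_E^{\rm op})$.

* Suppose $\eta_L=1$. For $\gamma\notin\Gamma_E$ we have $\chi^{\rm op}_{\gamma\alpha}\circ\gamma=(\chi^{\rm op}_\alpha)^{-1}$, so the two halves of $O$ cancel.
* Suppose $\kappa=1\ne\eta_L$. The contribution is $\chi^{\rm op}_\alpha(\delta_\alpha/\delta_{-\alpha})=\eta_L(\delta_\alpha\delta_{-\alpha})$.
* Suppose $\kappa=\eta_L\neq1$. The contribution is $\chi_\alpha^{\rm op}(N_{F_\alpha/L}\alpha(t))=1$. Also $\eta_L(\delta_\alpha\delta_{-\alpha})=1$, because the argument is a norm from $F_\alpha$.
* Otherwise $E_\alpha/L$ is biquadratic. The contribution is $\chi^{\rm op}_\alpha(N_{F_\alpha/L}\delta_\alpha)=(\kappa\eta_L)(\delta_\alpha\delta_{-\alpha})=\eta_L(\delta_\alpha\delta_{-\alpha})$.

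For the second equality, view roots as cocharacters of $\hat T$. Then

$$(2\rho)(-1)=\prod_O\ \prod_{\gamma\in\Gamma_F/\Gamma_L}\gamma(\alpha(-1)).$$

By the projection formula, the parameter of $\omega|_{T(F)}$ is the product over $O$ of the corestrictions from $W_L$ of the cocycles $w\mapsto\alpha(\eta_L(w))$. Corestriction is dual to the inclusion $T(F)\subset T(L)$.

If $\kappa=1$, this cocycle gives the character $\eta_L\circ\alpha$. If $\kappa\ne1$, then $\alpha$ maps $T_L$ to the norm-one torus $(\operatorname{Res}_{F_\alpha/L}\mathbb G_m)/\mathbb G_m$, sending $t$ to the class of $\delta_\alpha$. By Shapiro's lemma, the cocycle then gives $t\mapsto\eta_L(N_{F_\alpha/L}\delta_\alpha)$. ∎

**Lemma 3.3.** *If $\mathcal E_T\ne\emptyset$, then $\kappa\eta_L$ is unramified (possibly trivial) for every $\alpha\in R^0$.*

*Proof.* Let $\tilde\varphi\in\mathcal E_T$. Since $P_F=P_E$, the group $\tilde\varphi(I_F)$ acts on $\hat M$ through a finite cyclic group. By Steinberg's theorem it preserves a Borel pair $(B',T')$ of $\hat M$.

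The subgroup $\varphi(I_E)$ preserves this pair too. By [KS, Thm. 1.1.A], $(T'^{\,I_E})^\circ$ is a maximal torus of $(\hat M^{I_E})^\circ=\hat C$, and its centraliser in $\hat M$ is $T'$. Hence $T'=\hat T_0$. So $I_F$, acting through $T^{\rm op}$, preserves a positive system of $R^0$. It therefore sends no $\alpha\in R^0$ to $-\alpha$. ∎

## 4. The sign identity

Call $T\in\mathcal T$ *adapted* if $\theta_+$ is trivial on $T(F)_{0+}$. By Lemma 3.1, this holds whenever $\mathcal E_T\neq\emptyset$.

**Lemma 4.1.** *Let $T$ be adapted. Then $r_\alpha$ is $\Gamma_F$-invariant, and the elements $a_\alpha$ in (3), for $\alpha\notin R^0$, can be chosen $\Gamma_F$-equivariant.*

*Proof.* We have $\theta_+\circ\sigma=\theta_+^{-1}$ and $\Lambda\circ\sigma=\Lambda^{-1}$. Applying $\gamma\in\Gamma_F$ to the arguments in (3) therefore gives $r_{\gamma\alpha}=r_\alpha$, and $a_{\gamma\alpha}\equiv\gamma a_\alpha$ modulo principal units.

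The group $\mathrm{Gal}(E_\alpha/L)$ has order dividing $4$. Replace $a_\alpha$ by the average of $\kappa(\gamma)\gamma a_\alpha$ over this group. This preserves its class modulo principal units. Now extend equivariantly over $O$. ∎

Let $T$ be adapted, and let $i:T\to H'$ be an admissible $F$-embedding. Form $x$, $\epsilon_\sharp$, $\epsilon_f$ and $\vartheta_i$ from its base change $i_E$. The point $x$ is fixed by $\sigma$. Let $J_F(\alpha)$ be the set of jumps of $\mathfrak h_\alpha(F_\alpha)$ at $x$. For $t\in T(F)$ put

$$\epsilon_{\rm HM}(t)=\prod_{\substack{\alpha\in(R\smallsetminus R^0)/\Gamma_F\\ r_\alpha/2\in J_F(\alpha)}}\operatorname{sgn}_{k_{F_\alpha}^\times}(\bar\alpha),\qquad
\epsilon_{\rm Lu}(t)=\prod_{\substack{\alpha\in R^0/\Gamma_E\\ \kappa,\ \eta_L\text{ both ramified}}}\bar\alpha .$$

When $\kappa$ is ramified, $\bar\alpha=\pm1$, and we regard it as a complex sign. In §5 these two characters arise from the theorems of Hakim–Murnaghan and Lusztig.

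**Proposition 4.2.** *For $t\in T(F)$ we have $\Delta(\chi')=(\epsilon_\sharp\,\epsilon_f\,\epsilon_{\rm HM}\,\epsilon_{\rm Lu})(t)$.*

*Proof.* We prove the identity for the contribution of each orbit $O$. We keep the same symbols for these contributions and abbreviate $\Delta(\chi')$ to $\Delta$.

Rescale the valuation and all filtration indices so that $\operatorname{ord}(L^\times)=\mathbb Z$. Put $h=r_\alpha/2$. The set $J_F(\alpha)$ is a coset of $\operatorname{ord}(F_\alpha^\times)$, and

$$J_E(\alpha)=J_F(\alpha)+\operatorname{ord}(E_\alpha^\times).$$

If $[X_\alpha,X_{-\alpha}]=cH_\alpha$, the depths at $x$ of the two root vectors add up to $\operatorname{ord}c$. Hence $J_F(-\alpha)=-J_F(\alpha)$. When $\kappa\ne1$, take $X_\alpha\in\mathfrak h_\alpha(F_\alpha)$ and let $X_{-\alpha}$ be its conjugate over $L$. Then $c\in L^\times$. It follows that

$$J_F(\alpha)\subset\tfrac12\mathbb Z\ \text{ if }\kappa\ne1,\qquad J_F(\alpha)=\tfrac12\mathbb Z\ \text{ if $\kappa$ is ramified}.\tag{7}$$

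For $\alpha\notin R^0$, choose $a_\alpha$ as in Lemma 4.1. The element $\iota a_\alpha$ has valuation $-r_\alpha$ and transforms under $\Gamma_L$ by $\kappa\eta_L$. Since $p$ is odd,

$$h\in\tfrac12\mathbb Z\ \text{ if $\kappa\eta_L$ is unramified},\qquad h\in\tfrac14+\tfrac12\mathbb Z\ \text{ otherwise}.\tag{8}$$

**First suppose that $\eta_L$ is trivial or unramified.** Then $\epsilon_{\rm Lu}=1$. We also have $\epsilon_{\rm HM}=1$. This is clear for $\alpha\in R^0$, and otherwise there are three possibilities.

* If $\kappa=1$, then $2h\in\mathbb Z$, so $\alpha$ and $-\alpha$ contribute equal signs.
* If $\kappa$ is nontrivial and unramified, then $\bar\alpha$ has norm one and so is a square in $k_{F_\alpha}$.
* If $\kappa$ is ramified, then $h\notin J_F(\alpha)$ by (7) and (8).

*Case 0: $\eta_L=1$.* An element $\gamma\notin\Gamma_E$ interchanges the two halves of $O$. It preserves depths, jumps and toral invariants. So the halves contribute equally to $\epsilon_\sharp$ and to $\epsilon_f$, and both are $1$.

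We claim that $\chi'_{\gamma\alpha}\circ\gamma=(\chi'_\alpha)^{-1}$. This is clear unless $\alpha$ is ramified symmetric. In that case it follows from (4), using $a_{\gamma\alpha}=\gamma a_\alpha$, $\Lambda\circ\sigma=\Lambda^{-1}$, and the identity $\lambda(\Psi^{-1})=\lambda(\Psi)^{-1}$ for quadratic extensions. Hence $\Delta=1$.

When $\eta_L\ne1$ there are seven cases. In the table, "u" means nontrivial unramified and "r" means ramified.

| Case | $\kappa$ | $\eta_L$ | $\kappa\eta_L$ | type of $\alpha$ over $E$ |
|---|---|---|---|---|
| 1 | 1 | u | u | asymmetric |
| 2 | u | u | 1 | asymmetric |
| 3 | r | u | r | ramified symmetric |
| 4 | 1 | r | r | asymmetric |
| 5 | r | r | 1 | asymmetric |
| 6 | u | r | r | unramified symmetric |
| 7 | r | r | u | unramified symmetric |

By definition, $\epsilon_f=1$ outside Case 3, and $\Delta=1$ in the asymmetric cases.

*Cases 1 and 2.* The field $k_{E_\alpha}$ is quadratic over $k_L$. The element $\bar\alpha$ lies in $k_L$ in Case 1 and has norm one in Case 2. In both cases it is a square in $k_{E_\alpha}$, so $\epsilon_\sharp=1$.

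*Case 3.* Here $\alpha\notin R^0$ and $\epsilon_\sharp=1$. The quadratic character of $E_\alpha/EL$ is $\kappa_E=\kappa\circ N_{EL/L}$, which is trivial on $L^\times$. The toral invariant is $\kappa_E(c)$, with $c\in L^\times$ as above. Thus $\epsilon_f=1$.

The additive character $\Psi=\Lambda\circ\operatorname{tr}_{EL/E}$ is trivial on $L$. The Fröhlich–Queyrut theorem [FQ] says that $\varepsilon(\frac12,\mu,\Psi)=1$ for every character $\mu$ of $(EL)^\times$ trivial on $L^\times$. By (4),

$$\chi'_\alpha(2a_\alpha)=\varepsilon(\tfrac12,\kappa_E,\Psi)=1.$$

The element $2a_\alpha$ lies in $F_\alpha$ and has trace zero over $L$. Since $F_\alpha/L$ is ramified, $F_\alpha^\times$ is generated by $2a_\alpha$, $L^\times$ and the principal units. So $\chi'_\alpha$ is trivial on $F_\alpha^\times$, and $\Delta=1$.

**Now suppose that $\eta_L$ is ramified.** Recall that $\epsilon_\sharp=\epsilon_{\rm HM}=1$ if $\alpha\in R^0$, and $\epsilon_{\rm Lu}=1$ if $\alpha\notin R^0$.

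*Case 4.* Here $\epsilon_{\rm Lu}=1$, so assume $\alpha\notin R^0$. By (8), $-h\equiv h+\frac12\pmod{\mathbb Z}$. Also $J_E(\alpha)=J_F(\alpha)+\frac12\mathbb Z$. If $h\in J_E(\alpha)$, then exactly one of $J_F(\alpha)$ and $J_F(-\alpha)$ contains $h$. Otherwise neither does. Since $k_{E_\alpha}=k_{F_\alpha}$, we get $\epsilon_\sharp=\epsilon_{\rm HM}$.

*Case 5.* If $\alpha\in R^0$, the two $\Gamma_E$-orbits in $O$ give $\epsilon_{\rm Lu}=\bar\alpha\,\bar\alpha^{-1}=1$. If $\alpha\notin R^0$, then $E_\alpha=F_\alpha$ gives $\epsilon_\sharp=\epsilon_{\rm HM}$.

*Case 6.* Here $\epsilon_{\rm Lu}=1$. We have $J_F(\alpha)\subset J_E(\alpha)=\frac12\mathbb Z$, so (8) gives $\epsilon_\sharp=\epsilon_{\rm HM}=1$. The extension $E_\alpha/F_\alpha$ is ramified, so the unramified quadratic character of $E_\alpha^\times$ is trivial on $F_\alpha^\times$. Thus $\Delta=1$.

*Case 7.* The extension $F_\alpha/L$ is ramified, so $\bar\alpha=-1$ exactly when $\delta_\alpha$ has odd normalised valuation in $F_\alpha$. The extension $E_\alpha/F_\alpha$ is unramified, so $\Delta=\bar\alpha$. If $\alpha\in R^0$, this equals $\epsilon_{\rm Lu}$.

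If $\alpha\notin R^0$, then $h\in J_F(\alpha)=J_E(\alpha)$. Every term is $1$ when $\bar\alpha=1$. When $\bar\alpha=-1$, put $q=|k_L|$. Then

$$\epsilon_\sharp\,\epsilon_{\rm HM}=(-1)^{(q+1)/2}(-1)^{(q-1)/2}=-1=\Delta.\qquad∎$$

**Corollary 4.3.** *Let $T\in\mathcal T$ and let $i:T\to H'$ be admissible. Then $\mathcal E_T\neq\emptyset$ if and only if $T$ is adapted and $\vartheta_i|_{T(F)}=\omega\,\epsilon_{\rm HM}\,\epsilon_{\rm Lu}$.*

*Proof.* Both conditions imply that $T$ is adapted. For adapted $T$, equation (2), Lemma 3.2 and Proposition 4.2 give

$$\theta_{\chi_E^{\rm op}}=\vartheta_i\,\omega\,\epsilon_{\rm HM}\,\epsilon_{\rm Lu}\quad\text{on }T(F).$$

Now apply Lemma 3.1. ∎

## 5. The periods of $\pi_j$

Fix an admissible $j:S\to H'_E$. A *descent* of $j$ is a pair $(T,i)$, where $T\in\mathcal T$ and $i:T\to H'$ is an admissible $F$-embedding such that $i_E$ is $H'(E)$-conjugate to $j$.

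Identify $S$ with $jS$. Descents then correspond bijectively to the cosets $g\in H'(E)/S(E)$ for which ${}^gS=gSg^{-1}$ is $\sigma$-stable.

**Proposition 5.1.** *The multiplicity $m_{H'}(\pi_j)$ is the number of $H'(F)$-conjugacy classes of descents $(T,i)$ of $j$ with $\mathcal E_T\neq\emptyset$.*

### 5.1. Three known formulas

Put $\vartheta=\vartheta_j$. A Howe factorisation [K2, §3.6] gives twisted Levi subgroups

$$M=G^0\subset\dots\subset G^d=H'_E$$

containing $S$. Their root systems are the sublevel sets of $\alpha\mapsto r_\alpha$, and that of $M$ is $R^0$. It also gives $\vartheta=\vartheta_0\cdot\xi|_{S(E)}$, where $\vartheta_0$ has depth zero and $\xi$ is a character of $M(E)$ trivial on the image of the $E$-points of the simply connected cover of $M_{\rm der}$.

Put $U=M(E)_x$ and $U_+=M(E)_{x,0+}$. Let $\bar U=U/U_+$, and let $\bar S$ be the image of $S(E)$ in $\bar U$. Let $\mathsf M$ be the connected reductive quotient, over $k=k_F$, of the parahoric of $\operatorname{Res}_{E/F}M$ at $x$. The torus $S$ is maximally unramified in $M$, so it gives a maximal torus $\mathsf S\subset\mathsf M$. For a connected reductive $k$-group, put $e(\mathsf G)=(-1)^{\operatorname{rank}_k\mathsf G}$.

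Let $V_0$ be the representation of $\bar U$ induced from the Deligne–Lusztig representation of $\bar S\,\mathsf M(k)$ attached to $\vartheta_0$. Then $\pi_j$ is obtained from $V=V_0\otimes\xi$ by Yu's construction, extended additively.

**(a) The Deligne–Lusztig formula** ([DL, Thm. 4.2], extended to $\bar S\,\mathsf M(k)$ in [K2, §3.4]; the fixed-point argument does not use regularity).

The group $\bar S$ centralises $\mathsf S$. So the character of $V_0$ is supported on elements that act on $\mathsf M$ by inner automorphisms. Such an element has a canonical Jordan decomposition $su$, where $u\in\mathsf M(k)$ is the unipotent lift of the unipotent part of its image in $\mathsf M_{\rm ad}$. Put $\mathsf C_s=(\mathsf M^s)^\circ$, and let $Q$ denote Green functions. After induction to $\bar U$, the formula reads

$$\operatorname{tr}V_0(su)=e(\mathsf M)e(\mathsf S)\frac{|\mathsf S(k)|}{|\mathsf C_s(k)|}\sum_{g\in\bar U/\bar S,\ s\in{}^g\bar S}{}^g\vartheta_0(s)\,Q^{\mathsf C_s}_{{}^g\mathsf S}(u).\tag{9}$$

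**(b) Lusztig's formula** [Lus, Thm. 3.4]. Let $\mathsf C$ be a connected reductive $k$-group with a $k$-automorphism $\sigma$ satisfying $\sigma^2=1$. For a $\sigma$-stable torus $\mathsf A$, put $\mathsf A^+=(\mathsf A^\sigma)^\circ$. For any maximal $k$-torus $\mathsf T$ of $\mathsf C$,

$$\sum_{u\in\mathsf C(k)^\sigma\text{ unipotent}}Q^{\mathsf C}_{\mathsf T}(u)=\frac{e(\mathsf T)}{|\mathsf T(k)|}\sum_{c\in\mathsf C(k),\ {}^c\mathsf T\ \sigma\text{-stable}}e\big(Z_{\mathsf C}(({}^c\mathsf T)^+)\big).\tag{10}$$

**(c) The Hakim–Murnaghan formula** ([HM, Thm. 5.26], in the form of [Hak, Thm. 2.0.1]). We apply it to $\operatorname{Res}_{E/F}H'_E$ and $\sigma$. Restriction of scalars does not change the groups or representations in Yu's construction. Written as a sum over double cosets, the formula is

$$\dim\operatorname{Hom}_{H'(F)}(\pi_j,1)=\sum_g\dim\operatorname{Hom}_{({}^gU)^\sigma}({}^gV,\epsilon_g).\tag{11}$$

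Here $g$ runs over the elements of $H'(F)\backslash H'(E)/U$ for which $gx$ and all the ${}^gG^n$ are $\sigma$-stable. The character $\epsilon_g$ is $\operatorname{sgn}_{k^\times}\circ\det$ of the adjoint action on

$$\bigoplus_n({}^g\mathfrak g^{n+1}/{}^g\mathfrak g^n)(F)_{gx,\ r_n/2\,:\,r_n/2+},$$

where $r_n$ is the common value of $r_\alpha$ on the roots of $G^{n+1}$ outside $G^n$. The theorem is stated for irreducible $V$, and both sides are additive.

If ${}^gS=T_E$ is $\sigma$-stable, the root space decomposition shows that $\epsilon_g|_{T(F)}=\epsilon_{\rm HM}$.

### 5.2. Proof of Proposition 5.1

Call a descent *good* if $T$ is adapted and $\vartheta_i|_{T(F)}=\omega\,\epsilon_{\rm HM}\,\epsilon_{\rm Lu}$. By Corollary 4.3, we must count the classes of good descents. We first count them with signs, and then show that every sign is $+1$.

**Step 1: removing $\omega$.** Pull everything back to a tame $z$-extension of $H'$ over $F$. The projection is surjective on $F$-points and on $E$-points. So this changes neither the multiplicity nor the classes of good descents, and we may assume that $H'_{\rm der}$ is simply connected.

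Now $\omega$ is a quadratic character of $(H'/H'_{\rm der})(F)$, and hence has depth zero. It extends to a depth-zero character $\tilde\omega$ of $(H'/H'_{\rm der})(E)$. Twisting $\pi_j$ by $\tilde\omega^{-1}$ replaces $\vartheta$ by $\vartheta\tilde\omega^{-1}$. In Steps 2–5 we may therefore replace $\omega$ by $1$.

**Step 2: reduction to $\bar U$.** By Lemma 4.1, each good descent lies in a double coset occurring in (11). We treat one such double coset. After conjugating, we may assume it is represented by $1$. Then $M$ is defined over $F$ and $\sigma x=x$. Put $\epsilon=\epsilon_1$. We must compare $\dim\operatorname{Hom}_{U^\sigma}(V,\epsilon)$ with the good classes in $U^\sigma\backslash U/S(E)$.

The group $M_{\rm der}$ is simply connected, so $\xi$ factors through the tame torus $D=M/M_{\rm der}$. The group $D(F)_{0+}$ is the maximal pro-$p$ subgroup of $D(F)$. It is the image of $T(F)_{0+}$ for every tame maximal $F$-torus $T\subset M$ [K2, Lemma 3.1.3]. Hence it is also the image of $U_+^\sigma$.

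If $\xi$ is nontrivial on $D(F)_{0+}$, then the Hom space vanishes and no descent in this double coset is adapted. So assume that $\xi$ is trivial there.

The group $U_+$ is pro-$p$ and $p$ is odd, so $U^\sigma$ surjects onto $\bar U^\sigma$. Thus $\xi\epsilon$ is a character of $\bar U^\sigma$. It is trivial on unipotent elements, because their lifts are topologically unipotent.

We may also assume that $\vartheta$ is trivial on $Z_{H'}(F)$, since otherwise both sides vanish. Let $\bar Z$ be the image of $Z_{H'}(F)$ in $\bar U^\sigma$. It has finite index.

**Step 3: lifting tori.** We claim that reduction gives a bijection

$$U^\sigma\backslash\{g\in U/S(E):{}^gS\text{ is $\sigma$-stable}\}\ \longrightarrow\ \bar U^\sigma\backslash\{g\in\bar U/\bar S:{}^g\mathsf S\text{ is $\sigma$-stable}\}.$$

An element of $U_+$ normalising ${}^gS$ acts trivially on ${}^g\mathsf S$. It therefore centralises the maximal unramified subtorus of ${}^gS$, and so lies in ${}^gS$. Thus the fibre of $U/S(E)\to\bar U/\bar S$ through $g$ is the set of $U_+$-conjugates of ${}^gS$.

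Two maximally unramified maximal tori with the same point $x$ and the same reduction are $U_+$-conjugate ([DeB, §2.2], [K2, §3.4]). So if ${}^g\mathsf S$ is $\sigma$-stable, then $\sigma$ acts on this fibre, compatibly with the transitive action of $U_+$. By Glauberman's lemma on coprime actions, the fixed points form one nonempty $U_+^\sigma$-orbit. This proves the claim.

Similarly, if ${}^gS=T_E$, then $\bar T_g:={}^g\bar S\cap\bar U^\sigma$ is the image of $T(F)$.

**Step 4: averaging the character.** We average $\xi\epsilon\cdot\operatorname{tr}V_0$ over $\bar U^\sigma/\bar Z$. The Jordan decomposition commutes with $\sigma$. We may therefore insert (9) and sum over $u$ by (10).

An element $c\in\mathsf C_s(k)$ permutes the cosets $g$ in (9) and preserves ${}^g\vartheta_0(s)$. So the sum over $c$ cancels the factor $|\mathsf C_s(k)|^{-1}$. We obtain

$$\dim\operatorname{Hom}_{U^\sigma}(V,\epsilon)=\frac{e(\mathsf M)}{[\bar U^\sigma:\bar Z]}\sum_{\substack{g\in\bar U/\bar S\\ {}^g\mathsf S\ \sigma\text{-stable}}}\ \sum_{s\in\bar T_g/\bar Z}({}^g\vartheta\cdot\epsilon_{\rm HM})(s)\ e(\mathsf Z_{g,s}),\tag{12}$$

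where $\mathsf Z_{g,s}=Z_{\mathsf C_s}(({}^g\mathsf S)^+)$.

**Step 5: identifying $e(\mathsf Z_{g,s})$.** For a maximal $k$-torus $\mathsf T$ of a connected reductive $k$-group $\mathsf G$,

$$e(\mathsf G)e(\mathsf T)=(-1)^{\#\{\text{Frobenius orbits of roots}\}}.\tag{13}$$

Indeed, the left side is the parity of the number of positive roots that Frobenius makes negative. A pair of distinct opposite orbits contributes an even number of these roots. An orbit stable under $-1$ contributes an odd number.

Let ${}^gS=T_E$. The roots of $\operatorname{Res}_{E/F}T_E$ in $\operatorname{Res}_{E/F}M$ are the pairs $(\alpha,n)\in R^0\times\Gamma_F/\Gamma_E$, and $\sigma$ switches the second coordinate. Decomposing $\operatorname{Lie}\mathsf M$ shows that the roots of ${}^g\mathsf S$ in $\mathsf M$ are the $I_F$-orbits of those pairs with $0\in J_E(\alpha)$. Their Frobenius orbits correspond to the $\Gamma_E$-orbits of these $\alpha$. An element $t\in T(F)$ acts on the corresponding root space by $\bar\alpha$.

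Call such a root $b$ *real* if $\sigma b=-b$, and *imaginary* if $\sigma b=b$.

* The root is real if and only if some $\gamma\in I_L$ has $\kappa(\gamma)=\eta_L(\gamma)=-1$. Since $I_L$ has only one character of order two, this means that $\kappa$ and $\eta_L$ are both ramified. In that case $0\in J_E(\alpha)$ holds automatically, by (7).
* If the root is imaginary, some $\gamma\in I_L$ has $\kappa(\gamma)=1$ and $\eta_L(\gamma)=-1$. Then $\kappa\eta_L$ is ramified.

Let $s$ be the image of $t$. The roots of $\mathsf Z_{g,s}$ are the real roots with $\bar\alpha=1$. By (13),

$$e(\mathsf Z_{g,s})=e(\mathsf Z_{g,1})\,\epsilon_{\rm Lu}(t).$$

So the inner sum in (12) vanishes unless the descent is good. For a good descent it equals $e(\mathsf Z_{g,1})[\bar T_g:\bar Z]$. The $\bar U^\sigma$-orbit of $g$ has $[\bar U^\sigma:\bar T_g]$ elements. By Step 3, each class of good descents therefore contributes exactly $e(\mathsf M)e(\mathsf Z_{g,1})$.

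**Step 6: the sign is $+1$.** For a good descent, $\mathcal E_T\ne\emptyset$ by Corollary 4.3. By Lemma 3.3 there are no imaginary roots.

By (13), $e(\mathsf M)e(\mathsf Z_{g,1})$ is the parity of the number of Frobenius orbits of non-real roots. The orbits not stable under $-1$ come in pairs.

Suppose an orbit is stable under both $-1$ and $\sigma$. Both commute with Frobenius, which permutes the orbit cyclically. A cyclic group has at most one element of order two, so $\sigma$ acts on the orbit as $1$ or as $-1$. The orbit is then imaginary or real. Hence $\sigma$ pairs off the non-real orbits that are stable under $-1$, and the total number of non-real orbits is even. ∎

## 6. Proofs of the theorems

Put $\mathcal T^*=\{T\in\mathcal T:\mathcal E_T\neq\emptyset\}$. Each $T\in\mathcal T$ is elliptic, so $(\hat T^{\Gamma_F})^\circ=Z^\circ$. By Lemma 3.1, $\mathcal E/Z^\circ$ is finite.

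We use Tate–Nakayama–Kottwitz duality [Ko1], which identifies $H^1(F,T)$ with the character group of $\hat T^{\Gamma_F}/Z^\circ$. For an admissible embedding, the map $H^1(F,T)\to H^1(F,H')$ is dual to $Z\subset\hat T^{\Gamma_F}$. The restriction map $H^1(F,T)\to H^1(E,S)$ is dual to the norm $\hat S^{\Gamma_E}\to\hat T^{\Gamma_F}$.

### Proof of Theorem B(i)

By (5) and Proposition 5.1, the left side equals

$$\sum_{T\in\mathcal T^*}\#\{H'(F)\text{-classes of admissible embeddings }T\to H'\}.$$

Each $T$ embeds admissibly in $H$ by §2.4. Being elliptic, it then embeds admissibly in $H'$ [Ko1, §10]. The classes of embeddings are in bijection with the kernel of $H^1(F,T)\to H^1(F,H')$. This kernel has $|\hat T^{\Gamma_F}/Z|$ elements, and that number equals $|\mathcal E_T/Z|$ by Lemma 3.1. Summing over $T$ gives the result. ∎

### The base point descends

**Lemma 6.1.** *Every $T\in\mathcal T^*$ has an admissible $F$-embedding $i_T:T\to H$ whose base change is $H(E)$-conjugate to $j_0$.*

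*Proof.* We construct normalised a-data that are $\Gamma_F$-equivariant for $T$. Outside $R^0$, use Lemma 4.1.

For $\alpha\in R^0$, the character $\kappa\eta_L$ is unramified by Lemma 3.3. So there is a unit $b_\alpha$ that transforms under $\Gamma_L$ by $\kappa\eta_L$. Then $a_\alpha=b_\alpha/\iota$ transforms by $\kappa$, and we extend it equivariantly over its orbit.

For these a-data, the cocycle $n_a$ of $\Gamma_F$ restricts on $\Gamma_E$ to a cocycle defining $j_0$. Take $i_T=j_a$. ∎

### Proof of Theorem B(ii)

Let $T\in\mathcal T^*$. The map $i\mapsto c=\operatorname{inv}(i_T,i)$ is a bijection from the $H_\beta(F)$-classes of admissible embeddings $T\to H_\beta$ onto the fibre of $H^1(F,T)\to H^1(F,H)$ over $\beta$. By Lemma 6.1, $\operatorname{inv}(j_0,i_E)=\operatorname{res}c$.

Suppose that $j:S\to(H_\beta)_E$ has invariant $\nu$. Then Proposition 5.1 gives

$$m_{H_\beta}(\pi_j)=\#\{(T,c):T\in\mathcal T^*,\ c\in H^1(F,T),\ \operatorname{res}c=\nu,\ c|_Z=\beta\}.$$

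By (6), this is the left side of the formula in B(ii).

On the other hand, Lemma 3.1 shows that $\mathbb C[\mathcal E_T/Z^\circ]$ is the regular representation of $\hat T^{\Gamma_F}/Z^\circ$. As a representation of $\hat S^{\Gamma_E}\times Z$, we therefore have

$$\mathbb C[\mathcal E/Z^\circ]=\bigoplus_{T\in\mathcal T^*}\ \bigoplus_{c\in H^1(F,T)}(\operatorname{res}c)\boxtimes(c|_Z).$$

This proves the formula when $j$ exists. If no such $j$ exists, then $\nu$ and $\operatorname{res}\beta$ differ on $Z(\hat H)^{\Gamma_E}$, and both sides are zero. ∎

### Proof of Theorem A

For regular $\varphi$ we have $S_\varphi=\hat S^{\Gamma_E}$. So B(ii) is the stated formula for $m_{H_\beta}(\pi)$.

Let $\pi\in\Pi_\varphi(H)$. The character $\rho_\pi\boxtimes\beta$ can occur in $\mathbb C[\mathcal E/Z^\circ]$ only if $\operatorname{res}\beta=1$, that is, only if $\beta\in H^1(\mathrm{Gal}(E/F),H(E))$. Summing over $\beta$ shows that the left side of (1) equals $[\mathbb C[\mathcal E/Z^\circ]:\rho_\pi]$.

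The norm maps $S_\varphi^\circ$ onto $Z^\circ$, so $\mathcal E/Z^\circ=\mathcal E/S_\varphi^\circ$. Hence

$$\mathbb C[\mathcal E/Z^\circ]=\bigoplus_{\tilde\varphi\in\mathcal E/S_\varphi}\operatorname{Ind}_{S_{\tilde\varphi}S_\varphi^\circ}^{S_\varphi}1 .$$

Frobenius reciprocity now gives (1).

Finally, suppose $m_{H_\beta}(\pi_j)\ne0$. By Proposition 5.1 and Corollary 4.3, we may assume that $j=i_E$ and $\vartheta_j|_{T(F)}=\omega\,\epsilon_{\rm HM}\,\epsilon_{\rm Lu}$. We show that this character is trivial on $t=y\,\sigma(y)$ for every $y\in T(E)$.

We have $\omega(t)=1$, because the parameter of $\omega$ is trivial on $W_E$. Only Cases 4, 5 and 7 of Proposition 4.2 contribute to $\epsilon_{\rm HM}\epsilon_{\rm Lu}$. In these cases choose $\gamma\in I_L$ with $\eta(\gamma)=-1$. Then $\alpha(t)\equiv\alpha(y)^{1+\kappa(\gamma)}$ modulo the maximal ideal. This is a square in $k_{F_\alpha}$ in Case 4, and it is $1$ in Cases 5 and 7.

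Thus $\vartheta_j\circ\sigma=\vartheta_j^{-1}$. Inverting the character in Yu's construction gives the contragredient ([HM, Thm. 4.25]; see also [Z2]). Hence $\pi_j\circ\sigma\cong\pi_j^\vee$. ∎
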